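\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\CC}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\FF}{\mathbb{F}}\newcommand{\VV}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}\newcommand{\F}{\mathcal{F}}\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}\newcommand{\C}{\mathcal{C}}\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\Prd}{\mathscr{P}}\newcommand{\X}{\mathscr{X}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Proj}{\operatorname{Proj}}\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\bs}{\backslash}
\newcommand{\hG}{\widehat{\Gamma}}\newcommand{\hD}{\widehat{\mathbb{D}}}

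\title{Moduli Spaces of Symmetric Cubic Fourfolds over Rings of Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yu and Zheng identified the GIT moduli space of complex cubic fourfolds of a given symmetry type with a Looijenga compactification of a ball or type IV quotient, provided that the type contains a smooth cubic. We show that one cubic with ADE singularities suffices, and that the identification extends over a ring of integers with no prime inverted. The key case is trivial symmetry, where we prove the theorem of Laza and Looijenga over $\ZZ$: integral invariants of cubic forms correspond to integral meromorphic automorphic forms, and in every characteristic the ADE cubic fourfolds form the complement of one special divisor in the period space.
\end{abstract}

\section{Introduction}
The periods of complex cubic fourfolds are well understood. Voisin (\cite{Vo}) proved the Torelli theorem. Laza (\cite{La1,La2}) and Looijenga (\cite{Lo}) determined the periods of cubics with ADE singularities and described the GIT compactification by automorphic forms. Yu and Zheng (\cite{YZ}) carried these results over to every finite symmetry type containing a smooth cubic, generalizing \cite{ACT,LS,LPZ}. Their theorem is a standard tool in the study of automorphism groups (\cite{LZ,FWZ}), and it has an analogue for singular plane sextics (\cite{YZZ}).

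Less is known in mixed characteristic. Madapusi Pera (\cite{MP1}, theorem 5.14) showed that the period map of smooth cubic fourfolds is \'etale over $\ZZ[1/2]$, and an open immersion at suitable level. See \cite{AKPW} for the related Tate conjecture in characteristic $2$, and \cite{It} for the period map over $\QQ$. Achter (\cite{Ac}) extended several period maps to ball quotients over rings $\ZZ[\zeta_n,1/2n]$. To our knowledge, neither the ADE locus nor the GIT compactification has been treated in this setting. In this paper we treat both, at all primes and for all symmetry types with an ADE member.

Let $R$ be the graded ring of $\SL_6$-invariants of cubic forms over $\ZZ$, and $\overline\M=\Proj R$. Let $\cS$ be the integral model of the period space $\hG\bs\hD$ given by the theory of Shimura varieties (section \ref{sec:review}). Some power of the automorphic line bundle, say of weight $m$, descends to an ample line bundle $\cL$ on $\cS$. Let $\C_2,\C_6\subset\cS$ be the closures of the Hassett divisors of discriminants $2$ and $6$. Put
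\[
\cA=\bigoplus_{k\ge0}H^0(\cS-\C_2,\cL^k),\qquad \overline\cS=\Proj\cA .
\]
The complex fiber of $\overline\cS$ is Looijenga's compactification.

\begin{thm}[Main Theorem 1]\label{main1}
\begin{enumerate}[(i)]
\item The period map induces an isomorphism of graded rings $\cA\cong\bigoplus_kR_{2mk}$, hence an isomorphism $\overline\M\cong\overline\cS$ over $\ZZ$.
\item In every characteristic, a cubic fourfold with isolated singularities is stable if and only if its singularities are ADE. The ADE cubics form an open subscheme $\M_1\subset\overline\M$.
\item The isomorphism in (i) restricts to $\M_1\cong\cS-\C_2$. The singular cubics correspond to the points of $\C_6$.
\end{enumerate}
\end{thm}

Now fix a symmetry type $T=[(A,\lambda)]$, with projective group $\overline A$, space of cubic forms $\V$ and normalizer $N$ (section \ref{sec:setup}). Let $E$ be a sufficiently large number field. Let $\overline\F$ be the normalization of $\overline\M$ in the GIT quotient of $\PP\V_E$ by $N$, and let $\F\subset\F_1\subset\overline\F$ be the loci of smooth and of ADE cubics.

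\begin{thm}[Main Theorem 2]\label{main2}
Suppose that $\V_\CC$ contains an ADE cubic, not necessarily smooth.
\begin{enumerate}[(i)]
\item There is a finite group $\widetilde A\subset\hG$, an extension of $\overline A$ by a Weyl group, with the following property. Let $\D\subset\hD$ be its fixed locus, which is a ball or a type IV domain, $\Gamma$ its normalizer in $\hG$, and $\Ha_*\subset\D$ the preimage of $\C_2$. Then the period map gives isomorphisms
\[
\F_{1,\CC}\cong\Gamma\bs(\D-\Ha_*),\qquad\overline\F_\CC\cong\overline{\Gamma\bs\D}^{\Ha_*}.
\]
\item The morphism $\Gamma\bs\D\to\cS_\CC$ descends to $E$. Let $\pi\colon\cS_T\to\cS$ and $\overline\cS_T\to\overline\cS$ be the normalizations in the function field of $(\Gamma\bs\D)_E$. The isomorphisms in (i) extend to isomorphisms over $\cO_E$
\[
\F\cong\cS_T-\pi^{-1}(\C_2\cup\C_6),\qquad\F_1\cong\cS_T-\pi^{-1}(\C_2),\qquad\overline\F\cong\overline\cS_T .
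\]
\item Over $\cO_E[1/\#\overline A]$, the scheme $\overline\F$ is itself the GIT quotient of $\PP\V$ by $N$, and the geometric points of $\F_1$ classify the ADE cubic fourfolds of type $T$.
\end{enumerate}
\end{thm}

If $\V_\CC$ contains a smooth cubic, the Weyl group is trivial, and the complex fibers in (ii) are the isomorphisms of the two main theorems of \cite{YZ}. Our hypothesis cannot be weakened, since otherwise $\F_1$ is empty. Part (iii) can fail at primes dividing $\#\overline A$ (section \ref{sec:examples}). All statements concern coarse spaces, and we do not describe the boundary strata in positive characteristic.

\medskip
\noindent\textbf{Structure of the Paper}: Section \ref{sec:setup} sets up invariant theory over rings of integers, and section \ref{sec:review} collects known results on periods. In section \ref{sec:integral} we prove theorem \ref{main1}. As in \cite{Lo}, the two rings are compared in codimension one. The main work is to identify the ADE locus, for which we use the integral period map of $K3$ surfaces of degree $6$ and the $\QQ$-factoriality of the normalization of $\C_6$. In section \ref{sec:symmetric} we prove theorem \ref{main2}, and in section \ref{sec:examples} we give examples. The appendix treats ADE singularities in arbitrary characteristic.

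\medskip
\noindent\textbf{Convention}: A fourfold singularity over an algebraically closed field is \emph{ADE} if it has a formal equation $uv+h(x,y,z)$, where $h$ defines a rational double point. In characteristic zero this is the usual notion. A cubic is ADE if all its singular points are, so smooth cubics are ADE. The word \emph{stable} includes finiteness of the stabilizer.

\medskip
\noindent\textbf{Notation}:
\begin{enumerate}[]
\item $\VV$: the affine space over $\ZZ$ of cubic forms in $x_0,\dots,x_5$
\item $\VV^{sm}/\VV_1$: the loci of smooth/ADE cubics
\item $I$: the subspace of forms $x_0q(x_1,\dots,x_5)+c(x_1,\dots,x_5)$
\item $U$: the open subscheme $\cS-\C_2$
\item $\Prd$: the period map
\end{enumerate}

\section{General Setup: Symmetric Cubics over Rings of Integers}\label{sec:setup}
\subsection{Geometric Invariant Theory over a Base}
We use Seshadri's results (\cite{Se}) on a reductive group scheme acting linearly over a localization of a ring of integers. The invariant ring is finitely generated, and the quotient map is surjective. The invariants of positive degree cut out the unstable locus of each geometric fiber. Two geometric points have the same image exactly when their orbit closures meet.

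By the Hilbert--Mumford criterion, a cubic form $F$ fails to be stable if and only if there are linear coordinates and weights $w_0,\dots,w_5$, not all equal, such that
\begin{equation}\label{HM}
\text{every monomial of $F$ has weight at least }\tfrac12(w_0+\dots+w_5).
\end{equation}

\subsection{Symmetry Types}
Following \cite{YZ}, a symmetry type $T$ is a conjugacy class of pairs $(A,\lambda)$, where $A\subset\SL_6(\CC)$ is a finite group containing $\mu_6$ and $\lambda$ is a character of $A$. Put $\overline A=A/\mu_6$. Let $\V$ be the $\lambda$-eigenspace of $A$ on cubic forms, and $N\subset\SL_6$ the group of elements that normalize $A$ and preserve $\lambda$.

After conjugation we may assume $A\subset\SL_6(\cO_E)$, where $E$ is a number field containing the roots of unity of order $\#A$. The forms with integral coefficients give $\V$ an integral structure. Let $R_T$ be the integral closure of $R$ in $E[\V]^N$, and $\overline\F=\Proj R_T$.

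\begin{prop}\label{git}
The ring $R_T$ is finite over $R$, and $R_T\otimes\QQ=E[\V]^N$. If $\cO$ is the localization of $\cO_E$ at a prime not dividing $\#\overline A$, then
\[
R_T\otimes_{\cO_E}\cO=\cO[\V]\cap E[\V]^N .
\]
The geometric points of $\overline\F_\cO$ over the stable locus of $\overline\M$ are the isomorphism classes of stable cubics with a group of automorphisms of type $T$.
\end{prop}
Over a field, finiteness is due to Luna in characteristic zero; see \cite{BGM} for positive characteristic.
\begin{proof}
Let $p$ be the residue characteristic. The Sylow $p$-subgroup of $A$ lies in $\mu_6$, so it has a direct complement $A'$. Since $\cO[A']$ is a product of matrix algebras, the centralizer of $A'$ in $\GL_{6,\cO}$ is a product of general linear groups. The identity component $C$ of its intersection with $\SL_6$ is a reductive group scheme.

Let $F$ be a nonzero geometric point of $\V_\cO$ that is unstable for $\SL_6$. Kempf's optimal destabilizing flag (\cite{Ke}) depends only on the line through $F$, so $A'$ preserves it. By Maschke's theorem the flag has an $A'$-invariant splitting. This splitting gives a destabilizing one-parameter subgroup of $C$. Thus the elements of positive degree in $R$ cut out only the vertex of the spectrum of $\cO[\V]^C$. By the graded Nakayama lemma, $\cO[\V]^C$ is finite over $R\otimes\cO$.

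Its subring $\cO[\V]\cap E[\V]^N$ is therefore also finite over $R\otimes\cO$, and it is integrally closed in $E[\V]^N$. This proves the displayed equality. Inverting $p$ shows that $E[\V]^N$ is finite over $R_\QQ$. The first sentence follows by finiteness of normalization.

An $\cO[A']$-lattice is determined by its character, and so is its reduction. Hence, after enlarging $E$, the same elements of $\SL_6(\cO)$ represent the components of $N$ and those of the analogous group in characteristic $p$. The last assertion follows from Seshadri's results for $C$ on dividing by this finite group of components.
\end{proof}

\section{Review: Period Maps and Integral Models}\label{sec:review}
\subsection{Complex Period Map}
Let $\Lambda_0$ be the primitive cohomology lattice of a cubic fourfold. It is even, of signature $(20,2)$ and discriminant $3$. Let $\hD$ be one component of its period domain. Let $\hG$ be the group of isometries that preserve $\hD$ and act trivially on $\Lambda_0^*/\Lambda_0$; note that $-1\notin\hG$. The vectors of norm $2$, called roots, define an arrangement $\Ha_\Delta$. The vectors of norm $6$ and divisibility $3$ define an arrangement $\Ha_\infty$. The images of these arrangements in $\hG\bs\hD$ are the irreducible divisors $\C_{6,\CC}$ and $\C_{2,\CC}$.

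\begin{thm}[Laza \cite{La1,La2}, Looijenga \cite{Lo}]\label{LL}
Complex ADE cubic fourfolds are stable. The period map identifies their moduli space with $\hG\bs(\hD-\Ha_\infty)$, and the singular ones correspond to $\Ha_\Delta$. It identifies the automorphic line bundle with $\cO(2)$, and the $\hG$-invariant forms of weight $k$ on $\hD-\Ha_\infty$ with $R_{2k}\otimes\CC$. Thus $\overline\M_\CC$ is the Looijenga compactification $\overline{\hG\bs\hD}^{\Ha_\infty}$.
\end{thm}

The fixed locus $\D_B\subset\hD$ of a finite group $B\subset\hG$ is connected. It is the domain attached to an eigenspace of $B$. It is of type IV if the corresponding character is real, and a ball otherwise. Let $\Gamma_B$ be the normalizer of $B$ in $\hG$.

\begin{thm}[Yu--Zheng \cite{YZ}, appendix]\label{functorial}
If $\D_B\not\subset\Ha_\infty$, the finite morphism $\Gamma_B\bs\D_B\to\hG\bs\hD$ induces a finite morphism between the Looijenga compactifications for the arrangements $\D_B\cap\Ha_\infty$ and $\Ha_\infty$.
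\end{thm}

\subsection{Integral Models}
Fix a root $r$, and put $\Lambda_1=r^\perp$. Up to sign, this is the primitive lattice of a $K3$ surface of degree $6$. For $i=0,1$, let $\Sh_i$ be the Shimura stack over $\QQ$ of $\mathrm{SO}(\Lambda_i)$, with the discriminant kernel as level. The lattice $\Lambda_0$ gives $\ell$-adic local systems $\mathbf L_\ell$ on $\Sh_0$. The reflection $s_r$ gives an involution of $\Sh_0$ fixing the image of $\Sh_1$.

The discriminants $3$ and $6$ are squarefree, and both levels are hyperspecial away from $3$. In this situation we have the following results, which build on work of Kisin. See \cite{MP2} and \cite{MP1} for odd primes, \cite{KM} for the prime $2$, and \cite{AGHM}, section 4.4.

\begin{thm}\label{models}
The stacks $\Sh_i$ have regular separated models $\mathscr S_i$, flat and of finite type over $\ZZ$, with the following properties.
\begin{enumerate}[(i)]
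\item Over $\ZZ_{(p)}$, the stack $\mathscr S_i$ is the quotient of a regular quasi-projective scheme by a finite group.
\item The fibers of $\mathscr S_0$ are irreducible. The automorphic line bundle extends to $\mathscr S_0$, and a power descends to an ample line bundle on the coarse space. The system $\mathbf L_\ell$ extends over $\ZZ[1/\ell]$.
\item The map $\Sh_1\to\Sh_0$ extends to a finite morphism $\mathscr S_1\to\mathscr S_0$, and $s_r$ extends to $\mathscr S_0$.
\item Let $Y$ be smooth over $\ZZ_{(p)}$. A morphism $Y_\QQ\to\Sh_0$ extends to $Y\to\mathscr S_0$ if the pullbacks of $\mathbf L_\ell$ extend to local systems on $Y$ for all $\ell\ne p$.
\end{enumerate}
\end{thm}

We define $\cS$ to be the quotient of the coarse space of $\mathscr S_0$ by $s_r$. It is normal, its fibers are irreducible of dimension $20$, and $\cS_\CC=\hG\bs\hD$. The image of $\mathscr S_1$ is $\C_6$. By taking norms of divisors, a normal scheme with a finite cover by a regular scheme is $\QQ$-factorial. Hence \emph{both $\cS$ and the normalization of $\C_6$ are $\QQ$-factorial}.

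Consider the double cover of $\VV^{sm}_\QQ$ that trivializes the determinant of the primitive cohomology. Its period map to $\Sh_0$ is defined over $\QQ$, and $\mathbf L_\ell$ pulls back to the primitive part of $H^4(X,\ZZ_\ell(2))$ (\cite{MP1}, 5.13--5.14; see also \cite{It}). It follows that $\Prd\colon\VV_{1,\QQ}\to\cS_\QQ$ is defined over $\QQ$, and so is the complement $\C_{2,\QQ}$ of its image.

\begin{lem}\label{extension}
Let $Y\to\VV$ be a morphism, where $Y$ is integral and smooth over $\ZZ_{(p)}$. Suppose that all cubics over $Y_\QQ$ are ADE, that the generic one is smooth, and that its $\ell$-adic cohomology is unramified in codimension one on $Y$ for all $\ell\ne p$. Then $\Prd\colon Y_\QQ\to\cS$ extends to $Y$.
\end{lem}
\begin{proof}
By purity of the branch locus, the local systems extend to $Y$. So there is a finite \'etale cover $Y'\to Y$ on which $\Prd$ lifts generically to a scheme cover of $\Sh_0$ of level prime to $p$. That cover is finite over $\cS_\QQ$, so the lift is defined on all of $Y'_\QQ$ by normality. Theorem \ref{models}(iv) gives a morphism $Y'\to\cS$. It descends to $Y$ because its generic fiber does.
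\end{proof}

\subsection{$K3$ Surfaces of Degree Six}
Let $\mathsf K$ be the stack over $\ZZ_{(p)}$ of quasi-polarized $K3$ surfaces of degree $6$.

\begin{prop}\label{k3}
For every $p$ there is a quasi-finite morphism $\kappa\colon\mathsf K\to\C_6\subset\cS$ that sends a general complex surface $\{q=c=0\}\subset\PP^4$ to $\Prd(x_0q+c)$.
\end{prop}
\begin{proof}
On a finite \'etale cover of $\mathsf K$, the period map extends to a quasi-finite morphism to $\mathscr S_1$. This is proved in \cite{MP1} for odd $p$. For $p=2$ it is proved on the smooth locus of $\mathsf K$ in \cite{KM} with its erratum, and in \cite{IIK}.

We check that $\mathsf K$ is smooth when $p=2$. It is smooth at $(S,H)$ unless the de Rham class of $H$ lies in $F^2$ (\cite{De}). In that case Mazur's theorem (\cite{BO}, 8.26) writes the crystalline class of $H$ as $x+2z$, where the Frobenius image $\phi x$ is divisible by $4$. From $(\phi x,\phi x)=4\,(x,x)^\sigma$ we see that $4$ divides $(x,x)$. Then $4$ divides $H^2=6$, which is false.

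The composite to $\cS$ descends to $\mathsf K$, because it does so over $\CC$. The comparison with nodal cubics is in \cite{Ha}, section 4.2.
\end{proof}

\section{Period Map and Compactification over the Integers}\label{sec:integral}
\subsection{Generic Points of the Fibers}
Fix a prime $p$. Let $\eta$ and $\nu$ be the generic points of $\VV_{\FF_p}$ and $I_{\FF_p}$. By lemma \ref{extension}, the period map extends to $\VV^{sm}$ over $\ZZ_{(p)}$. We also need it near $\nu$.

\begin{lem}\label{weyl}
There is a quasi-finite morphism $Y\to\VV$ whose image contains $\nu$, with the following properties. The scheme $Y$ is smooth over $\ZZ_{(p)}$, with irreducible fibers of dimension $56$. All cubics over $Y_\QQ$ are ADE, and $\Prd$ extends to $Y$. Some point $y_0$ over $\nu$ maps to a point of $\C_6$ whose closure has dimension $19$.
\end{lem}
\begin{proof}
Write $f(y)=F(1,y_1,\dots,y_5)$, and consider
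\[
Y=\{(F,y)\in\VV\times\mathbb A^5\mid f=\partial_1f=\dots=\partial_4f=0\text{ at }y\}.
\]
This is a vector bundle of rank $51$ over $\mathbb A^5$, and it contains $I\times\{0\}$. Put $y_0=(\nu,0)$.

For the generic form $\nu=x_0q+c$, the quadrics $\{q=0\}$ and $\{q=x_5=0\}$ are smooth. The surface $\{q=c=0\}$ is smooth too, so the cubic has only one singular point. Near $y_0$, the equations $\partial_1f=\dots=\partial_4f=0$ define a smooth curve over $\VV$ with coordinate $y_5$. On this curve $df=\partial_5f\,dy_5$. On its fiber over $\nu$, the function $f$ has a zero of order exactly two, because $q$ does not vanish on the orthogonal complement of $\{x_5=0\}$.

Thus, \'etale locally at $y_0$, the map $Y\to\VV$ is a finite flat double cover branched exactly along the discriminant. In characteristic zero the monodromy around the discriminant is a reflection, so it becomes trivial on this cover. The discriminant contains no fiber of $\VV\to\operatorname{Spec}\ZZ$, and the cubics near $\nu$ have at most one node. After shrinking $Y$ around $y_0$, lemma \ref{extension} therefore extends $\Prd$ to $Y$.

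On $I\times\{0\}$ near $y_0$, this extension agrees with $\kappa$, since it does so on the generic fiber. The space $I_{\FF_p}$ has dimension $50$. The pairs $(q,c)$ defining a given smooth polarized surface depend on $24+2+5=31$ parameters. Since $\kappa$ is quasi-finite, the last assertion follows.
\end{proof}

\begin{prop}\label{dominant}
The point $\Prd(\eta)$ is the generic point of $\cS_{\FF_p}$.
\end{prop}
For odd $p$ this also follows from \cite{MP1}, theorem 5.14.
\begin{proof}
The generic point of $Y_{\FF_p}$ lies over $\eta$, so the closure of $\Prd(\eta)$ contains $\Prd(y_0)$. If the proposition fails, then $\Prd(\eta)=\Prd(y_0)\in\C_6$ for dimension reasons. After a finite extension of the residue field of $\eta$, the corresponding point of $\mathscr S_0$ then lifts to $\mathscr S_1$. On $\mathscr S_1$ the root $r$ is a nonzero section of $\mathbf L_\ell$. So an open subgroup of the monodromy group of smooth cubic fourfolds in characteristic $p$ fixes a nonzero primitive class. But this group is Zariski-dense in the orthogonal group, by a theorem of Deligne (\cite{KS}, theorem 11.4.9). This is a contradiction.
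\end{proof}

\subsection{Invariants and Automorphic Forms}
\begin{proof}[Proof of theorem \ref{main1}(i)]
Let $\VV^\circ\subset\VV$ be the largest open subset on which $\Prd$ is a morphism to $U$. It contains $\VV_{1,\QQ}$. By proposition \ref{dominant}, it also contains the generic point of every $\VV_{\FF_p}$. So its complement has codimension at least two. Hence $\Prd^*\cL$ is trivial on $\VV^\circ$, and a trivialization gives a ring homomorphism
\[
\Phi\colon\cA\longrightarrow H^0(\VV^\circ,\cO)=\ZZ[\VV].
\]
Over $\CC$ the trivialization is unique up to a constant. By theorem \ref{LL}, the map $\Phi_\QQ$ is therefore an isomorphism onto $\bigoplus_kR_{2mk}\otimes\QQ$.

Since $U$ is normal, a homogeneous $f\in\cA_\QQ$ lies in $\cA$ exactly when it is regular at the generic point of every $\cS_{\FF_p}$. By proposition \ref{dominant}, the local ring of $\VV$ at $\eta$ dominates the local ring of that point, and both are discrete valuation rings. So $f\in\cA$ if and only if $\Phi(f)$ has integral coefficients.
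\end{proof}

Since $\cL|_U$ is ample, the natural map $U\to\Proj\cA=\overline\M$ is an open immersion (EGA II, 4.5.2). Let $\VV_U$ be the open set of semistable forms with image in $U$. By construction $\VV^\circ\subset\VV_U$, and the quotient map $\VV_U\to U$ extends $\Prd$. Hence $\VV_U=\VV^\circ$. By theorem \ref{LL} we have $\VV_{U,\QQ}=\VV_{1,\QQ}$. It remains to prove $\VV_U=\VV_1$ in characteristic $p$. For the rest of this section we work over $\ZZ_{(p)}$.

\subsection{Periods of ADE Cubics}
\begin{lem}\label{criterion}
Let $Y$ be a normal integral scheme, flat and of finite type over $\ZZ_{(p)}$. Let $F\colon Y\to\VV$ be a morphism that sends $Y_\QQ$ and the generic points of $Y_{\FF_p}$ into $\VV_U$. If the period map extends to a morphism $\theta\colon Y\to\cS$, then $F(Y)\subset\VV_U$.
\end{lem}
\begin{proof}
The open set $Y'=F^{-1}(\VV_U)$ has complement of codimension at least two, and $\theta=\Prd\circ F$ on $Y'$. Since $\C_2$ is $\QQ$-Cartier, $\theta^{-1}(\C_2)$ has pure codimension one. It misses $Y'$, so it is empty.

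By normality, the trivialization of $\theta^*\cL$ on $Y'$ extends to $Y$. Then $\theta^*f=\Phi(f)\circ F$ for all $f\in\cA$. Given $y\in Y$, choose $f$ of positive degree that does not vanish at $\theta(y)\in U$. The invariant $\Phi(f)$ does not vanish at $F(y)$, so $F(y)$ is semistable. The two resulting morphisms $Y\to\overline\M$ agree on $Y'$, hence everywhere. So $F(y)\in\VV_U$.
\end{proof}

\begin{prop}\label{inclusion1}
We have $\VV_1\subset\VV_U$.
\end{prop}
\begin{proof}
We know that $\eta\in\VV_U$. Lemma \ref{criterion} applied to $\VV^{sm}$ gives $\VV^{sm}\subset\VV_U$. Applied to the scheme of lemma \ref{weyl}, it gives $\nu\in\VV_U$.

Let $F$ be a singular ADE cubic. Since $\VV_U$ is invariant, we may assume $F\in I$. By lemma \ref{projection}, the set $I_1=I\cap\VV_1$ is the locus where $\{q=c=0\}$ is a surface with at worst rational double points. This locus is open. By Artin's theorem (\cite{Ar1}), the family of surfaces has a simultaneous minimal resolution, as an algebraic space, over a finite surjective cover of an \'etale neighborhood of $F$. Normalize a dominating component of this cover. We obtain a normal integral scheme $Y$ and a dominant quasi-finite morphism $Y\to I_1$ with $F$ in its image.

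The resolutions are $K3$ surfaces, quasi-polarized by $\cO(1)$. Proposition \ref{k3} thus gives a morphism $Y\to\mathsf K\to\cS$ that extends the period map. For dimension reasons, the generic points of $Y_{\FF_p}$ map to $\nu\in\VV_U$. Lemma \ref{criterion} now gives $F\in\VV_U$.
\end{proof}

\subsection{Surjectivity}
\begin{prop}\label{inclusion2}
Every cubic in $\VV_U$ is stable and has isolated singularities.
\end{prop}
\begin{proof}
Let $F\in\VV_U(k)$, with $k$ algebraically closed of characteristic $p$. Suppose that $F$ is not stable. Choose coordinates as in \eqref{HM}, and lift $F$ to the Witt ring $W(k)$ without adding monomials. The generic fiber of the lift is not stable. But it lies in the open set $\VV_U$, which contradicts theorem \ref{LL}.

For the second assertion we adapt the proof of van der Waerden's purity theorem. Let
\[
J=\{(F,x)\in\PP\VV_U\times\PP^5\mid x\text{ is a singular point of }F\}.
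\]
This is an open subset of a projective bundle over $\PP^5$, so it is smooth with irreducible fibers. Let $\C'$ be the normalization of $\C_6\cap U$. The scheme $J$ dominates $\C_6\cap U$, so we get a morphism $g\colon J\to\C'$. By lemma \ref{weyl}, the image of $J_{\FF_p}$ has dimension $19$.

In characteristic zero, $J$ is finite over $\PP\VV_U$, so its quotient by $\SL_6$ is normal and finite over $\C'_\QQ$. This map is birational, because a general singular cubic has one singular point. Hence $g_\QQ$ is the geometric quotient by $\SL_6$.

At a point $(F,x)$ of $J$, write $F(tx+v)=t\,q(v)+F(v)$. Then $q$ is a quadratic form with values in $\cO(1,1)$ on the tautological quotient bundle of $\PP^5$. That bundle has rank $5$ and determinant $\cO(0,1)$. So the half-discriminant $\delta$ of $q$ is a section of
\[
\cO(5,5)\otimes\cO(0,-2)=\cO(5,3).
\]
As a polynomial in the coefficients of $q$, the half-discriminant is irreducible over $\QQ$ and nonzero modulo every prime. Thus the zero locus $\Theta\subset J$ of $\delta$ is an invariant prime divisor, flat over $\ZZ_{(p)}$.

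Its generic fiber is the preimage of a prime divisor of $\C'_\QQ$. Let $\Theta'\subset\C'$ be the closure of that divisor. Since $\C'$ is $\QQ$-factorial, a multiple $a\Theta'$ is Cartier. The special fiber of $\Theta'$ has dimension at most $18$, so $g^*(a\Theta')$ does not contain $J_{\FF_p}$. It is therefore a positive multiple of $\Theta$. We conclude that a positive power of $\cO(5,3)$ is pulled back from $\C'$.

Suppose that $F$ is singular along a curve $Z$. The complete curve $\{F\}\times Z\subset J$ maps to one point of $U$, so $g$ contracts it. Then $\cO(5,3)$ has degree zero on it. But this degree is $3\deg Z>0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main1}(ii), (iii)]
By lemma \ref{stableADE}, a stable cubic with isolated singularities is ADE. Propositions \ref{inclusion1} and \ref{inclusion2} then give $\VV_1=\VV_U$, and show that all these forms are stable. This proves (ii) and the isomorphism $\M_1\cong U$.

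The singular cubics in $\PP\VV_U$ are the image of $J$. They form an irreducible closed invariant set, whose image in the geometric quotient $U$ is closed and irreducible. By theorem \ref{LL}, this image is $\C_6\cap U$.
\end{proof}

\section{Period Maps for Symmetric Cubic Fourfolds}\label{sec:symmetric}
\subsection{Automorphisms of ADE Cubics}
We first work over $\CC$. For $x\in\hD$, let $\hG_x$ be its stabilizer, and $W_x\subset\hG_x$ the Weyl group of the roots orthogonal to $x$.

\begin{prop}\label{family}
There is a $\hG$-equivariant analytic family $\X\to\hD-\Ha_\infty$ of ADE cubic fourfolds such that $\X_x$ has period $x$. For every $x$, the map $\hG_x\to\Aut(\X_x)$ is surjective with kernel $W_x$.
\end{prop}
\begin{proof}
We first show that the ADE cubics with a nontrivial automorphism have codimension at least two. The smooth ones have at most $14$ moduli (\cite{GL}). So it suffices to consider a very general singular cubic $x_0q+c$. Its $K3$ surface has Picard number one and degree $6$, hence no nontrivial automorphism (\cite{Hu}, corollary 15.2.12). An automorphism of the cubic therefore fixes $x_1,\dots,x_5$, after scaling, and sends $x_0$ to $ax_0+l(x_1,\dots,x_5)$. This forces $lq=(a-1)c$, so the automorphism is trivial.

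Next, an element of $\hG$ that fixes a divisor of $\hD$ pointwise has an eigenspace of dimension at least $20$. Such a space is not isotropic. So the eigenvalue is $\pm1$, and the eigenspace has dimension at least $21$. A nontrivial such element is thus $\pm s_v$ for a primitive vector $v$ of positive norm. The norm of $v$ divides twice its divisibility, which is $1$ or $3$. Hence $v$ is a root or $v^\perp\subset\Ha_\infty$. It follows that for $x\notin\Ha_\infty$, the group $W_x$ is generated by all the pseudo-reflections of $\hG_x$.

Let $X$ be the cubic with period $x$, and $\Sigma$ the germ of a Luna slice at $X$. Let $\Omega$ be the germ of $\hD$ at $x$. By Chevalley's theorem $\Omega/W_x$ is smooth. Theorem \ref{LL} gives
\[
\Sigma/\Aut(X)\cong(\Omega/W_x)\big/(\hG_x/W_x).
\]
On both sides a finite group acts on a smooth germ, freely in codimension one. So the isomorphism lifts to an equivariant isomorphism $\Sigma\cong\Omega/W_x$, with $\Aut(X)\cong\hG_x/W_x$ (\cite{Pr}). Pull back the family over $\Sigma$ to $\Omega$.

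For two such local families, the space of isomorphisms is finite over the base, since the cubics are stable. It is bijective over a dense open set. By normality it has a unique section. Thus the local families glue, and the action of $\hG$ lifts uniquely.
\end{proof}

\subsection{Global Period Map and Compactifications}
\begin{proof}[Proof of theorem \ref{main2}]
Let $B\subset\hG$ be a finite group with $\D_B\not\subset\Ha_\infty$. It acts on the fibers of $\X$ over the connected manifold $\D_B-\Ha_\infty$. Projective representations of finite groups are rigid, so its image in $\Aut(\X_x)$ has a symmetry type $T(B)$ independent of $x$. If $T(B)=T$, we obtain a holomorphic map
\[
\psi_B\colon\Gamma_B\bs(\D_B-\Ha_\infty)\longrightarrow\F_{1,\CC}.
\]
It is finite, since both sides are finite over $\M_{1,\CC}$.

Call $x\in\D_B-\Ha_\infty$ \emph{general} for $B$ if $W_x\subset B$. The general points are those outside the hyperplanes $r^\perp$, for the roots $r$ with $s_r\notin B$. If there are any, they form the complement of a proper analytic subset.

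The map $\psi_B$ is injective on classes of general points. Indeed, suppose that $x$ and $x'$ are general and have the same image. By proposition \ref{family}, there is $\gamma\in\hG$ with $\gamma x=x'$ such that $\gamma B\gamma^{-1}$ and $B$ have the same image in $\Aut(\X_{x'})$. Both groups contain the kernel $W_{x'}$. So they are equal, and $\gamma\in\Gamma_B$.

Every point $(\X_x,\overline A)$ of $\F_{1,\CC}$ is the image of a general point for some $B$, namely the preimage of $\overline A$ in $\hG_x$. The group $\hG$ has finitely many conjugacy classes of finite subgroups, and $\F_{1,\CC}$ is irreducible. Hence there is a group $B=\widetilde A$ that has general points and for which $\psi_B$ is surjective. It is an extension of $\overline A$ by $W_x$, for $x$ general. This $\psi_B$ is finite and generically bijective onto a normal variety, so it is biholomorphic.

By proposition \ref{git} and theorems \ref{LL} and \ref{functorial}, the normal varieties $\overline\F_\CC$ and $\overline{\Gamma\bs\D}^{\Ha_*}$ are finite over $\overline\M_\CC$. A biholomorphic map over $\overline\M_\CC$ between dense Zariski-open subsets of two such varieties extends to an algebraic isomorphism (\cite{YZ}, lemma 5.4). This proves (i).

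By (i), the normalization of $\cS_E$ in the function field of $\overline\F_E$ is a model of $\Gamma\bs\D$ over $E$. Over $\overline\QQ$ it is the only model compatible with the map to $\cS$, since isomorphisms between reduced finite covers are rigid. Now theorem \ref{main1}(i) shows that $\overline\F$ and $\overline\cS_T$ are normalizations of the same scheme in the same field. So they are isomorphic. Normalization commutes with restriction to the open subschemes $U$ and $U-\C_6$. Theorem \ref{main1}(iii) thus gives the other two isomorphisms in (ii). Part (iii) follows from proposition \ref{git} and theorem \ref{main1}(ii).
\end{proof}

\section{Examples and Related Constructions}\label{sec:examples}
\subsection{A Type without Smooth Members}
Let $\overline A=\ZZ/5$ act with weights $(1,1,2,2,3,4)$. Write $a=(x_0,x_1)$ and $b=(x_2,x_3)$. The invariant cubics are
\[
F=x_4Q(a)+x_0Q_0(b)+x_1Q_1(b)+t\,x_4^2x_5+x_5^2L(b),
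\]
where $Q,Q_0,Q_1$ are quadratic and $L$ is linear. All of them are singular at the zeros of $Q$ on the line $b=x_4=x_5=0$, so the theorems of \cite{YZ} do not apply.

The base locus consists of the planes $b=x_4=0$ and $a=x_5=0$. By Bertini's theorem and the partial derivatives on these planes, a general complex $F$ has no other singular points. Take $Q=x_0x_1$ and $x_0=1$. Give $x_5$ weight $1$ and the other variables weight $2$. The leading part of $F$ is $x_1x_4+Q_0(b)+x_5^2L(b)$, so the two singular points have type $A_3$.

Thus theorem \ref{main2} applies, and $\dim\D=\dim\PP\V-\dim N=11-9=2$. The generator has a determinant of order $5$, and it acts by this determinant on the Griffiths residue spanning the period line. So $\D$ is a ball.

At most three hyperplanes of $\Ha_\infty$ pass through a point of $\hD$ (\cite{Lo}). For a point of $\D$, an element of $\widetilde A$ of $5$-power order lifting the generator must fix their normal vectors. These vectors are then orthogonal to the whole eigenspace defining $\D$, which is impossible since $\D\not\subset\Ha_\infty$. Hence $\Ha_*$ is empty. The quotient $\Gamma\bs\D$ has no cusps, because $\QQ(\zeta_5)$ is not imaginary quadratic. So $\overline\F_\CC=\F_{1,\CC}$ is a compact quotient of the two-dimensional ball.

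\subsection{Cubic Threefolds}
Let $\overline A=\ZZ/3$ act on $x_5$ alone, so that $\V$ consists of the forms $G(x_0,\dots,x_4)+t\,x_5^3$. The $N$-invariants are spanned by the products $f(G)\,t^{d/5}$, where $f$ is an $\SL_5$-invariant of degree $d$. Theorem \ref{main2} thus extends the description in \cite{ACT,LS} of the GIT moduli space of cubic threefolds to $\cO_E[1/3]$, including characteristic $2$.

At $3$, part (iii) fails for these coordinates. Take
\[
G=x_0^2x_1+x_1^2x_2+x_2^2x_3+x_3^2x_0+x_4^3
\]
in characteristic $3$. It is fixed by $\ZZ/5$ acting with the distinct weights $(1,3,4,2,0)$. By Kempf's argument in proposition \ref{git}, its semistability can be tested on the diagonal torus. The product of its monomials is $(x_0\cdots x_4)^3$, so $G$ is semistable. Hence $G+x_5^3$ is semistable for $N$. But $x_4^3+x_5^3=(x_4+x_5)^3$, so $G+x_5^3$ is a cone and is unstable for $\SL_6$. Thus the integral $N$-invariants are not finite over $R$ at this prime.

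\appendix
\section{ADE Singularities in Arbitrary Characteristic}
We work over an algebraically closed field. In characteristic zero, the results below are known from the work of Wall (\cite{Wa}) and Laza (\cite{La1}).

\subsection{Absolutely Isolated Points}
A singular point is \emph{absolutely isolated} if it is isolated and the singularities stay isolated under any sequence of blowups of singular points. We use two facts from the classification of rational double points (\cite{Li}, section 24, and \cite{Ar2}). Let $h(x,y,z)$ define an isolated double point.
\begin{enumerate}[(a)]
\item It is a rational double point if and only if it is absolutely isolated.
\item If it is not, then in suitable formal coordinates $h$ has order at least $4$ for the weights $(1,1,2)$, or order at least $6$ for the weights $(1,2,3)$.
\end{enumerate}
To recall (b), note that the type is $A_n$ unless the quadratic part is a square $z^2$. In that case consider the cubic part of $h(x,y,0)$. If it has a simple factor, the type is $D_n$. If it vanishes, the first alternative holds. If it is $y^3$, then after a substitution $z\mapsto z+ax^2$ one finds $E_6$, $E_7$, $E_8$ or the second alternative.

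If the quadratic part of a fourfold hypersurface singularity is not a square, it splits off a hyperbolic plane. The equation is then $uv+h(x,y,z)$ in suitable formal coordinates, also in characteristic $2$.

\begin{lem}\label{absolute}
A singular point $uv+h(x,y,z)$ is absolutely isolated if and only if $h$ defines a rational double point. In particular, the latter condition is independent of the coordinates.
\end{lem}
\begin{proof}
The singular locus is that of $h$, placed in $u=v=0$. The $u$-chart and the $v$-chart of the blowup are smooth along the exceptional divisor. The $x$-chart has equation $uv+h(x,xy,xz)/x^2$, and the other two charts are similar. If $h$ has multiplicity at least $3$, the blowup is singular along a curve in the exceptional divisor. If $h$ has multiplicity $2$, the new equations are $uv+h'$, where $h'$ is the strict transform of $h$. Iterate and apply (a).
\end{proof}

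\subsection{Projection and Stability}
\begin{lem}\label{projection}
The cubic $X=\{x_0q+c=0\}$ is ADE if and only if $S=\{q=c=0\}\subset\PP^4$ is a surface with at worst rational double points.
\end{lem}
\begin{proof}
Under either hypothesis, $q$ is irreducible and does not divide $c$. For $X$, this follows from the shape of its tangent cone at $e=(1:0:\dots:0)$ and from its irreducibility. For $S$, it holds because a normal complete intersection surface is integral and spans $\PP^4$. So $X$ has the form $uv+h$ at $e$. Moreover, the blowup $X'$ of $X$ at $e$ is the blowup of $\PP^4$ along $S$, with local equation $sq+tc=0$ in $\PP^4\times\PP^1$.

If $S$ has a point of embedding dimension $4$, then $X'$ is singular along the line above it, and neither hypothesis holds. Otherwise, the ideal of $S$ is formally $(u,h(x,y,z))$ at each point. Then $X'$ has the chart $uv=h$ and the smooth chart $u=vh$. By lemma \ref{absolute}, each hypothesis is equivalent to all singular points of $X'$ being absolutely isolated.
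\end{proof}

\begin{lem}\label{stableADE}
A cubic fourfold with an isolated singular point that is not ADE is not stable.
\end{lem}
\begin{proof}
Write $F=x_0q+c$, with local equation $f=q+c$. In each case we give weights satisfying \eqref{HM}. If $q$ can be written in $x_4,x_5$ alone, use $(0,2,2,2,3,3)$. Otherwise $f=uv+h$, where $h$ is an isolated double point that is not rational. By (b), there are formal coordinates $y_1,\dots,y_5$ in which $f$ has order at least $4$ for the weights $(1,1,2,2,2)$, or order at least $6$ for $w=(1,2,3,3,3)$. Take the linear part of $y_i$ as $x_i$. Changing $y_i$ by nonlinear terms of at least its own weight does not affect these orders.

In the first case we may therefore assume $y_i=x_i$, and use $(0,1,1,2,2,2)$.

In the second case, $y_1^2$ is the only nonlinear monomial of weight less than $3$. After a linear change of the last three coordinates, we may assume $y_i=x_i$ for $i\ne3$ and $y_3=x_3-ax_1^2$. If $a=0$, use $(0,1,2,3,3,3)$.

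Suppose $a\ne0$. After a linear change of $x_4,x_5$, the monomial $y_3y_4$ does not occur in $f$. Consider the weights $w'=(1,2,2,3,4)$. The substitution between $x$ and $y$ is homogeneous for $w'$. The monomials in $y$ with $w\ge6$ and $w'\le5$ are
\[
y_3y_4,\quad y_3^2,\quad y_1y_3^2,\quad y_1y_2y_3,\quad y_1^3y_3 .
\]
So the part of $f$ with $w'\le5$ is $y_3g$, where
\[
g=(\alpha+\beta x_1)(x_3-ax_1^2)+\gamma x_1x_2+\epsilon x_1^3 .
\]
This part has degree at most $3$ in $x$, because $f$ does. As $y_3$ has degree $2$, the polynomial $g$ has degree at most $1$. This forces $\alpha=\beta=\gamma=\epsilon=0$. So the weights $(0,1,2,2,3,4)$ satisfy \eqref{HM}.
\end{proof}

\end{document}
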